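\documentclass[a4paper]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{question}{Question}

\newcommand{\cof}{\operatorname{cof}}
\newcommand{\crit}{\operatorname{crit}}
\newcommand{\lh}{\operatorname{lh}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\Lp}{\operatorname{Lp}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\restr}{\mathbin{\upharpoonright}}
\newcommand{\chang}{\twoheadrightarrow}

\begin{document}

\title{Determinacy from a J\'onsson cardinal at $\aleph_\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that if $\aleph_\omega$ is J\'onsson and GCH holds at all sufficiently large $\aleph_n$, then $M_\omega^\#$ exists and the axiom of determinacy holds in $L(\R)$. The previous lower bound, due to Adolf, was $0^\P$. The same conclusion follows from GCH and higher Chang conjectures below $\aleph_\omega$. The main tool is a boundedness argument that does not depend on the shape of the iteration trees in the covering lemma.
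\end{abstract}

\section{Introduction}

\begin{definition}
A cardinal $\kappa$ is \emph{J\'onsson} if every structure of size $\kappa$ in a countable language has a proper elementary substructure of size $\kappa$. We write $(\nu^+,\nu)\chang(\theta^+,\theta)$ if every structure on $\nu^+$ in a countable language has an elementary substructure $X$ with $|X|=\theta^+$ and $|X\cap\nu|=\theta$.
\end{definition}

No $\aleph_n$ is J\'onsson, and the case of $\aleph_\omega$ was open for decades. Fernandes \cite{Fer} has just shown, from an extendible cardinal, that $\aleph_\omega$ can be J\'onsson in a model of GCH. The known lower bounds are much weaker. Donder and Koepke \cite{DK} and Koepke \cite{Koe} obtained inner models with measurable cardinals. Adolf \cite{Ado19}, continuing his work with Cox and Welch on mutual stationarity \cite{ACW}, proved that a J\'onsson cardinal $\kappa<\aleph_\kappa$ yields $0^\P$, the sharp for a strong cardinal. He asked whether it yields a Woodin cardinal \cite[Question 3]{Ado19}. For $\aleph_\omega$, and under GCH, we obtain infinitely many.

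\begin{thm}\label{first}
Assume that $2^{\aleph_n}=\aleph_{n+1}$ for all sufficiently large $n$. If $\aleph_\omega$ is J\'onsson, then $M_\omega^\#$ exists and $\mathsf{AD}$ holds in $L(\R)$.
\end{thm}

The theorem applies in particular when there is a mutually stationary sequence on the $\aleph_n$ whose cofinalities converge to $\aleph_\omega$, since $\aleph_\omega$ is then J\'onsson (see \cite{Ado19}). Adolf's theorem needs no cardinal arithmetic. We have not been able to remove ours, so his question remains open in ZFC alone.

Only the following consequence of the J\'onsson property is used.

\begin{thm}\label{second}
Assume that for all sufficiently large $n$ we have $2^{\aleph_n}=\aleph_{n+1}$ and there are infinitely many $m$ with $(\aleph_{m+1},\aleph_m)\chang(\aleph_{n+1},\aleph_n)$. Then $M_\omega^\#$ exists and $\mathsf{AD}$ holds in $L(\R)$.
\end{thm}

Chang conjectures compose, so it suffices that GCH and $(\aleph_{n+2},\aleph_{n+1})\chang(\aleph_{n+1},\aleph_n)$ hold for all large $n$. For $n>1$, Schindler \cite{Schi} derived a strong cardinal from one such conjecture and an instance of GCH. Adolf \cite{Ado21} derived projective determinacy from GCH and $(\aleph_{\omega+1},\aleph_{\omega+2},\ldots)\chang(\aleph_1,\aleph_2,\ldots)$.

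The argument of \cite{Ado19} iterates a small mouse past the collapse of the core model and uses cofinalities to force infinitely many drops. Beyond $0^\P$ these drops need not lie on one branch of the tree. We proceed differently. Under GCH, a Chang hull can be closed under sequences of length $2^{\aleph_0}$ and more. Its collapse need not contain the small mouse, but it does contain a tree whose branches describe only substructures of that mouse. This tree bounds the heights of the relevant iterates, and the bound contradicts weak covering. The same device shows that covering fails for lower part models. These are the two inputs of a core model induction.

Section 2 states the inner model theory that we quote. Section 3 constructs the hulls and treats lower part models. Section 4 treats core models and proves both theorems. We end with open questions and a note on the origins of the methods.

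\section{Preliminaries}

We follow the conventions of \cite{Ste10}. Results proved for Jensen's indexing carry over by \cite{Fuc}. Premice are built over a set of ordinals $x$, which we identify with its transitive closure. We write $o(M)$ for the height of $M$, and $M|\xi$ for its initial segment of height $\xi$ without top extender.

A premouse is \emph{countably iterable} if every countable premouse that embeds elementarily into it is $(\omega_1+1)$-iterable. For $A\subseteq\alpha$, the \emph{lower part} $\Lp(A)$ is the union of the sound, countably iterable premice over $A$ that project to $\alpha$. These are linearly ordered by end-extension, and $o(\Lp(A))\le\alpha^+$.

A \emph{nice operator} on $H_\kappa$ is a model operator $F$, defined on a cone in $H_\kappa$, that condenses well, relativizes well and determines itself on generic extensions; see \cite{SS,Wil,ST}. If $F$ is rudimentary closure, then $F$-premice are ordinary premice, and the reader may keep this case in mind. Iterability of an $F$-premouse includes the demand that its iterates be $F$-premice. We use condensation in the following form: a structure that embeds elementarily into an $F$-premouse over $x$, by a map fixing $x$ pointwise, is an $F$-premouse. If $F^\#$ or $M_1^{F,\#}$ is defined on the whole cone, with iterability for trees in $H_\kappa$, it is again a nice operator.

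Throughout, $\chi$ is a limit cardinal of large cofinality such that $V_\chi$ is sufficiently elementary in $V$.

\begin{fact}\label{core}
Work in a model of ZFC that is closed under a nice operator $F$ and under $F^\#$, with both definable. Let $x$ be in the cone of $F$, and suppose that there is no fully iterable $M_1^{F,\#}(x)$. Then the core model $K=K^F(x)$ exists and has the following properties.
\begin{itemize}
\item[(a)] $K$ is a fully iterable $F$-premouse with no Woodin cardinal, and no active level of $K$ has a Woodin cardinal. Thus, for a cardinal $\delta$ of $K$, the least level $Q(\delta)$ containing a witness that $\delta$ is not Woodin has no extenders above $\delta$.
\item[(b)] If $\eta\ge\max(\omega_2,|x|^+)$ is a cardinal of $K$, then $\cof(\eta^{+K})\ge|\eta|$.
\item[(c)] Let $\pi\colon H\to V_\chi$ be elementary, where $H$ is transitive and closed under $\omega$-sequences and $\pi$ fixes $x\cup\{x\}$ pointwise. Let $\Omega\in\operatorname{ran}(\pi)$ be a cardinal. Then $\pi^{-1}(K|\Omega)$ does not move in its coiteration with $K$. It is an initial segment of the last model of a normal tree on $K$.
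\item[(d)] $K\models\square_\eta$ for every cardinal $\eta$ of $K$ above $x$.
\end{itemize}
\end{fact}

For existence, (a) and (b), see \cite{Ste96,MS,JS}. Clause (c) is part of the induction that proves the main theorem of \cite{MSS}, and (d) is due to Schimmerling and Zeman \cite{SZ}. These sources treat ordinary premice. We use their relativizations to $F$, as is customary in core model inductions \cite{SS,Ste05}.

Call a putative normal tree $\T$ \emph{guided} if, for each limit $\alpha<\lh(\T)$, the well-founded part of $\M^\T_\alpha$ has an initial segment $Q$ with the following properties: $Q$ is an $F$-premouse, it has no extenders above $\delta=\delta(\T\restr\alpha)$, and it contains a witness that $\delta$ is not Woodin.

\begin{lemma}\label{guided}
In the situation of Fact~\ref{core}, let $\gamma$ be a successor cardinal of $K$, and let $M'$ embed elementarily into $K|\gamma$ by a map fixing $x$ pointwise. Then all models of a guided tree on $M'$ are well-founded.
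\end{lemma}

\begin{proof}
We show by induction that the tree follows the strategy pulled back from $K$. At a limit stage, let $c$ be the branch taken, let $Q$ be as above and minimal, and let $b$ be the branch chosen by the strategy.

The $F$-premouse $\M_b$ has no active level with a Woodin cardinal, so one of $Q$ and $\M_b$ is an initial segment of the other. If $\M_b$ were a proper initial segment of $Q$, it would be sound. Then $b$ would not drop, and $\delta$ would be Woodin in an elementary image of $M'$, which is impossible.

So a witness that $\delta$ is not Woodin lies in the well-founded parts of both $\M_b$ and $\M_c$. Hence $b=c$ by the uniqueness theorem for branches \cite[Section 6]{Ste10}.
\end{proof}

We use the core model induction in the following form.

\begin{fact}[Woodin, Steel]\label{cmi}
Let $\kappa$ be a strong limit cardinal, let $\mu<\kappa$ satisfy $\mu^{\aleph_0}=\mu>2^{\aleph_0}$, and let $g\subseteq\operatorname{Col}(\omega,\mu)$ be generic. Assume:
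\begin{itemize}
\item[(i)] $\cof(o(\Lp(A)))\le\mu$ for every bounded $A\subseteq\kappa$;
\item[(ii)] in $V$ and in $V[g]$, if $F$ is a nice operator on $H_\kappa$, then $F^\#$ and $M_1^{F,\#}$ are defined on its cone.
\end{itemize}
Then $\mathsf{AD}$ holds in $L(\R)^{V[g]}$. Moreover $M_\omega^\#$ exists and $\mathsf{AD}$ holds in $L(\R)^V$.
\end{fact}

This is the induction of \cite[Section 1]{Ste05}. It is not displayed there as a separate theorem, so we explain how it is extracted. The induction through the levels of $L(\R)^{V[g]}$ produces operators defined on sets of size $\mu$, and at each step it asks for the mice $M_n^{F,\#}$. Steel's hypothesis, a failure of square, enters in two places.

First, it gives the small cofinality in (i). It follows that if $Y$ is a countably closed hull of size $\mu$ with $\mu\cup\{A\}\subseteq Y$, then the collapse of $Y$ computes the lower part over the collapse of $A$ correctly. This is what extends the operators to $A$: one pushes forward a level of the lower part, or a branch, from a sufficiently large hull. The step is local to $A$, and a version below a regular cardinal is carried out in \cite[Section 3]{Tra}. Second, the failure of square gives (ii) for the extended operators.

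\section{Closed Chang hulls}

\begin{definition}
We call $(\theta,\lambda)$ a \emph{Chang pair} if
\begin{itemize}
\item $\omega_2\le\theta=\theta^{<\theta}$, $\lambda=\nu^+>\theta^+$ and $\lambda^{<\theta}=\lambda$;
\item for every $G\colon{}^{<\theta}\lambda\to\lambda$ there is $y\subseteq\lambda$, closed under $G$, with $\theta\subseteq y$, $|y\cap\nu|=\theta$ and $|y|=\theta^+$.
\end{itemize}
A \emph{Chang hull} for $(\theta,\lambda)$ is an $X\prec V_\chi$ such that $\theta\cup\{\theta,\lambda\}\subseteq X$, ${}^{<\theta}X\subseteq X$, $|X\cap\nu|=\theta$ and $|X\cap\lambda|=\theta^+$.
\end{definition}

Being a Chang pair depends only on $H_{\lambda^+}$. A Chang pair has Chang hulls containing any given parameter. To see this, take an elementary substructure of $V_\chi$ of size $\lambda$ that includes $\lambda$ and is closed under ${<}\theta$-sequences, enumerate it by $\lambda$, and let $G$ code the enumeration, the Skolem functions and the formation of sequences.

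For a Chang hull $X$ we write $\pi\colon H\to V_\chi$ for the inverse of the transitive collapse, and $\kappa_X=X\cap\theta^+$ for its critical point. The symbol $\theta^+$ always denotes the true successor. Then
\[
{}^{<\theta}H\subseteq H,\qquad \theta<\kappa_X<\theta^+,\qquad \pi(\kappa_X)=\theta^+,\qquad \pi(\theta^+)=\lambda .
\]

\begin{lemma}\label{jonsson}
If $\aleph_\omega$ is J\'onsson, then for all sufficiently large $n$ there are infinitely many $m$ with $(\aleph_{m+1},\aleph_m)\chang(\aleph_{n+1},\aleph_n)$.
\end{lemma}

\begin{proof}
By a theorem of Kleinberg \cite[Section 8]{Kan}, $\aleph_\omega$ is $\aleph_{n_0}$-Rowbottom for some $n_0$. Let $n\ge n_0$ and $l>n$, and suppose that there is a counterexample for each $m\ge l$. Take $X\prec V_\chi$ containing the sequence of counterexamples, with $|X\cap\aleph_\omega|=\aleph_\omega$ and $|X\cap\aleph_l|\le\aleph_n$. Let $m$ be least with $|X\cap\aleph_{m+1}|>\aleph_n$. Then $m\ge l$, $|X\cap\aleph_{m+1}|=\aleph_{n+1}$ and $|X\cap\aleph_m|=\aleph_n$. This contradicts the choice of the $m$-th counterexample.
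\end{proof}

\begin{lemma}\label{closure}
Let $2\le n<m$, assume $2^{\aleph_j}=\aleph_{j+1}$ for $n-1\le j\le m$, and assume $(\aleph_{m+1},\aleph_m)\chang(\aleph_{n+1},\aleph_n)$. Then $(\aleph_n,\aleph_{m+1})$ is a Chang pair.
\end{lemma}

\begin{proof}
Write $\theta=\aleph_n$, $\rho=\aleph_{m-1}$, $\nu=\rho^+$ and $\lambda=\nu^+$. Given $G$, take $X_0\prec V_\chi$ with $G\in X_0$, $|X_0\cap\lambda|=\theta^+$ and $|X_0\cap\nu|=\theta$. Then $X_0\cap\lambda$ has order type $\theta^+$. Since $|H_\nu|=\nu$, we have $|X_0\cap H_\nu|=\theta$.

We claim that $\sup(X_0\cap\nu)$ has cofinality $\theta$. Otherwise let $c$ be cofinal in $X_0\cap\nu$ with $|c|<\theta$. The map $a\mapsto\langle a\cap\xi:\xi\in c\rangle$ is injective on the $\theta^+$ many subsets of $\nu$ in $X_0$, but it takes at most $\theta^{<\theta}=\theta$ values.

There are only $\nu$ functions from ${}^{<\theta}\rho$ to $\nu$, so only $\theta$ of them lie in $X_0$. Choose $z\subseteq\rho$ of size $\theta$ that includes $\theta$ and is closed under all $f\colon{}^{<\theta}\rho\to\rho$ in $X_0$. Put
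\[
X=\{f(s): f\in X_0,\ \operatorname{dom}(f)={}^{<\theta}\rho,\ s\in{}^{<\theta}z\}.
\]
Then $X_0\prec X\prec V_\chi$, $X\cap\rho=z$ and $|X\cap\nu|=\theta$. As $\nu$ and $\lambda$ are regular and greater than $|{}^{<\theta}\rho|=\rho$, the hulls $X$ and $X_0$ have the same suprema in $\nu$ and in $\lambda$. Hence $|X\cap\lambda|=\theta^+$.

Let $s$ be a sequence from $X\cap\lambda$ of length less than $\theta$. It is bounded in $X_0\cap\lambda$, so an injection in $X_0$ turns it into a sequence from $X\cap\nu$. By the claim, that sequence is bounded in $X_0\cap\nu$, so a second injection in $X_0$ turns it into a member of ${}^{<\theta}z\subseteq X$. Thus $s\in X$, and $y=X\cap\lambda$ is closed under $G$.
\end{proof}

We now describe how $H$ approximates a small structure that it may not contain. Fix an infinite cardinal $\mu$ and a language of size at most $\mu$. A \emph{chain} is a finite or infinite sequence $M_0\to M_1\to\cdots$ of transitive structures in $H_{\mu^+}$ and elementary maps. A \emph{realization} of a chain in $M$ is a commuting sequence of elementary embeddings $M_i\to M$.

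\begin{lemma}\label{template}
Let $X$ be a Chang hull for $(\theta,\lambda)$, let $2^\mu<\theta$, and let $M$ be any structure of size at most $\theta$. Then there is a tree $T\in H$, of cardinality at most $\theta^+$ in $H$, whose nodes are finite chains with additional labels, such that:
\begin{itemize}
\item[(a)] to each realization $r$ of a finite chain in $M$ one can assign a node $t(r)\in T$ over that chain, so that $t(r')$ extends $t(r)$ whenever $r'$ extends $r$;
\item[(b)] if $b\in V$ is an infinite branch of $T$, then the direct limit of its chain embeds elementarily into $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $B$ be the set of infinite chains that have no realization in $M$. Then $|B|\le2^\mu<\theta$, so $B\in H$.

For $c\in B$, the realizations of finite initial segments of $c$ form a well-founded tree of size at most $\theta^\mu=\theta$. Let $\rho_c$ be its rank function. All these ranks lie below a single $\eta<\theta^+$, and $\eta\in H$.

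In $H$, let $T$ consist of all finite sequences $\langle(d_i,f_i):i<k\rangle$ such that
\begin{itemize}
\item $d_i$ is a chain of length $i+1$, and $d_{i+1}$ extends $d_i$;
\item $f_i$ maps $\{c\in B:c\text{ extends }d_i\}$ into $\eta$;
\item $f_{i+1}(c)<f_i(c)$ whenever $c\in B$ extends $d_{i+1}$.
\end{itemize}
The bound on the size of $T$ follows from $\lambda^{<\theta}=\lambda$ by elementarity.

For (a), take $f_i(c)=\rho_c(r\restr(i+1))$. This function has size less than $\theta$, so it belongs to $H$. For (b), if the chain $c$ of a branch were in $B$, then $\langle f_i(c):i<\omega\rangle$ would be strictly decreasing. So $c$ has a realization in $M$.
\end{proof}

The first application is the failure of covering for lower parts.

\begin{lemma}\label{lower}
Let $(\theta,\nu^+)$ be a Chang pair with $2^{\aleph_0}<\theta$, and let $A\subseteq\alpha<\nu$. Then $\cof(o(\Lp(A)))\le\theta$.
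\end{lemma}

\begin{proof}
Suppose not, and let $\gamma=o(\Lp(A))\le\nu$. Take a Chang hull $X$ with $A,\alpha\in X$, and put $(\bar A,\bar\alpha,P)=\pi^{-1}(A,\alpha,\Lp(A))$. Then $|P|\le\theta$, and $\gamma^*=\sup(X\cap\gamma)<\gamma$ has uncountable cofinality.

\emph{Step 1: a mouse beyond $P$.} For $\delta<\gamma$, let $R_\delta$ be the least level of $\Lp(A)$ of height at least $\delta$ that projects to $\alpha$. Put $R=R_{\gamma^*}$, and let $n$ be such that $\rho_{n+1}(R)\le\alpha<\rho_n(R)$. We have $\gamma^*=\alpha^{+R}$.

All critical points in $R$ exceed $\alpha$, so Jensen's analysis of collapsing levels applies without protomice (compare \cite{Sch}). It gives a club $C\subseteq\gamma^*$ such that $R$ is the direct limit of the $R_\delta$ for $\delta\in C$. The connecting map $R_\delta\to R_{\delta'}$ is the identity on $\delta$, preserves the standard parameter, and is definable from $\delta$ and $\delta'$ over $\Lp(A)$.

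Since $X$ is countably closed, $X\cap C$ is cofinal in $\gamma^*$. Let $R'$ be the direct limit of the $\pi^{-1}(R_\delta)$ for $\delta\in X\cap C$. It has an $n$-embedding into $R$ extending $\pi\restr P$, and it satisfies $R'|\bar\alpha^{+R'}=P$ and $\rho_{n+1}(R')\le\bar\alpha$. Its core $M$ is a sound, countably iterable premouse over $\bar A$ of size at most $\theta$. It projects to $\bar\alpha$, and $M|\bar\alpha^{+M}=P$.

\emph{Step 2: $M\in H$.} Expand $M$ by a constant for $P$, and let $T$ be given by Lemma~\ref{template} with $\mu=\omega$. Let $T^+\in H$ be the tree of pairs $(t,s)$, where $t\in T$ lies over a chain $M_0\to\dots\to M_k$ and $s$ is a commuting sequence of elementary embeddings $s_i\colon P^{M_i}\to P$.

Call $S\subseteq T^+$ \emph{rich} if, for every node in $S$ and every $a\in P$, there is a proper extension of the node in $S$ whose last embedding has $a$ in its range. The largest rich set $S$ is obtained by transfinite pruning, which is absolute, so $S\in H$. The nodes that come from realizations in $M$ form a rich set, so they lie in $S$.

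Suppose that two nodes of $S$ both have $a\in P$ in the range of their last embeddings. We claim that the two preimages of $a$ satisfy the same formulas in the respective last structures. By dovetailing, extend the two nodes to infinite branches through $S$ whose embeddings have the same total range $Z\subseteq P$. Let $M'$ and $M''$ be the two direct limits. They embed elementarily into $M$, so they are sound, iterable and project to their bases. Both $P^{M'}$ and $P^{M''}$ are the transitive collapse of $Z$.

By comparison, one of $M'$ and $M''$ is an initial segment of the other. A proper initial segment that projects to the base would lie below the common $P^{M'}=P^{M''}$, so $M'=M''$. The claim follows, since $a$ has the same preimage in both.

Therefore the theory of $M$ with parameters from $P$ can be read off from $S$, and it belongs to $H$. Every element of $M$ is definable from such parameters, so $M\in H$.

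\emph{Step 3.} The map $\pi$ fixes hereditarily countable sets, so $H$ believes that $M$ is countably iterable. Then $M$ is an initial segment of $\Lp(\bar A)^H=P$, which is absurd.
\end{proof}

\section{Core models in Chang hulls}

Let $\kappa=\aleph_\omega$, and assume the hypothesis of Theorem~\ref{second}. Then $\kappa$ is a strong limit. By Lemma~\ref{closure}, every sufficiently large $\theta<\kappa$ forms a Chang pair with arbitrarily large $\lambda<\kappa$.

\begin{thm}\label{step}
If $F$ is a nice operator on $H_\kappa$, then $F^\#$ and $M_1^{F,\#}$ are defined on its cone.
\end{thm}

We begin with sharps. Given $B$ in the cone, take a Chang pair $(\theta,\lambda)$ with $B\in H_\theta$, and a Chang hull containing $B$ and $F\restr H_\lambda$. By condensation, $\pi$ restricts to an elementary map from $L^F_{\theta^+}[B]$ to $L^F_\lambda[B]$. Its critical point $\kappa_X$ is less than the cardinal $\theta^+$, so the derived ultrafilter measures all subsets of $\kappa_X$ in $L^F[B]$. Any fewer than $\theta$ of its members have nonempty intersection, by the closure of the hull. Kunen's argument now gives $F^\#(B)$. Applying this to $F^\#$, we see that $(F^\#)^\#$ is also defined on the cone.

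Now fix $x$ in the cone, and let $\mu=|x|\cdot\aleph_0$. Choose Chang pairs $(\theta_1,\lambda_1)$ and $(\theta,\lambda)$ with
\[
2^\mu<\theta_1\qquad\text{and}\qquad\theta^+=\lambda_1 .
\]
Here $\lambda$ can be arbitrarily large below $\kappa$. Let $B$ code $H_{\lambda^+}$, and let $N$ be $(F^\#)^\#(B)$ cut at the critical point of its top extender. Then $N$ is a model of ZFC that is closed under $F$ and $F^\#$, and both pairs are Chang pairs in $N$.

It suffices to show that $N$ has a fully iterable $M_1^{F,\#}(x)$. That mouse is then iterable in $V$ for trees in $H_\lambda$, and the mice and strategies obtained for different $\lambda$ agree. So suppose otherwise. \emph{Until the end of the proof of Theorem~\ref{step} we work in $N$.} Let $K=K^F(x)$.

\begin{lemma}\label{limit}
$\theta^+$ is a limit cardinal of $K$.
\end{lemma}

\begin{proof}
Suppose $\lambda_1=\eta^{+K}$, and let $\vec C\in K$ be a $\square_\eta$-sequence. Take a Chang hull $X$ for $(\theta_1,\lambda_1)$ containing $\vec C$ and $\eta$, and let $\delta=\sup(X\cap\lambda_1)$. Then $\cof(\delta)=\theta_1^+$, and $X\cap\delta$ is closed under limits of $\omega$-sequences. So $X$ contains $\theta_1^+$ limit points $\xi$ of $C_\delta$. The ordinals $\otp(C_\xi)$ are distinct members of $X\cap(\eta+1)$, but this set has size $\theta_1$.
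\end{proof}

Let $\sigma>\lambda$ be a strong limit cardinal of cofinality $\theta$. Then $\sigma^\mu=\sigma$, and $\sigma^{+K}=\sigma^+$ by Fact~\ref{core}(b). Fix a Chang hull $X$ for $(\theta,\lambda)$ containing $x$ and $\sigma$, and put
\[
\bar K=\pi^{-1}(K|\sigma^{++}),\qquad\bar\sigma=\pi^{-1}(\sigma),\qquad\tau=\bar\sigma^{+H}=\bar\sigma^{+\bar K}.
\]
We have $\bar K|\kappa_X=K|\kappa_X$. By Lemma~\ref{limit}, $\kappa_X$ is a limit cardinal of both models.

Fact~\ref{core}(c) gives a normal tree on $K$ whose last model end-extends $\bar K$. Let $\M_\alpha$, $E_\alpha$ and $i_{0,\alpha}$ be its models, extenders and embeddings. Let $\beta$ be least such that $\M_\beta$ is the last model or $\lh(E_\beta)\ge\tau$, and let $\T$ be the tree restricted to $\beta+1$.

Put $\ell_\alpha=\lh(E_\alpha)$ for $\alpha<\beta$, and $\ell_\beta=\tau$. For every $\alpha\le\beta$, the ordinal $\ell_\alpha$ is a successor cardinal of $\bar K$ above $\kappa_X$, and $\M_\alpha|\ell_\alpha=\bar K|\ell_\alpha$. In particular $\ell_\alpha<\bar\sigma$ for $\alpha<\beta$, so $\beta\le\bar\sigma$.

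Let $\gamma=\kappa_X^{++K}$ and $M=K|\gamma$. By Lemma~\ref{limit}, $|M|=\theta$. We show next that $\T$ uses only $M$.

\begin{lemma}\label{small}
If $\alpha\le\beta$ and the branch to $\alpha$ does not drop, then $i_{0,\alpha}(\gamma)>\ell_\alpha$.
\end{lemma}

\begin{proof}
Suppose not, and write $i=i_{0,\alpha}$. Then $i(M)=\bar K|i(\gamma)$, so $k=\pi\circ i\restr M$ embeds $M$ elementarily into an initial segment of $K$.

Let $\eta=\crit(k)$. If $i$ moves an ordinal below $\kappa_X$, then $\eta=\crit(i)$. In that case $i(\eta)\ge\kappa_X$, because all extenders used have length greater than the cardinal $\kappa_X$. Otherwise $\eta=\kappa_X$. In both cases
\[
\eta\le\kappa_X\qquad\text{and}\qquad k(\eta)\ge\theta^+ .
\]

Let $\zeta=\eta^{+K}<\gamma$. Then $i(\zeta)$ is a cardinal of $\M_\alpha$ below $\ell_\alpha$, so it equals $i(\eta)^{+\bar K}$. Hence $k(\zeta)=k(\eta)^{+K}$, which has cofinality at least $\theta^+$ by Fact~\ref{core}(b). This has two consequences.
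\begin{itemize}
\item Since $|\zeta|\le\theta$, the ordinal $\zeta^*=\sup k[\zeta]$ is less than $k(\zeta)$.
\item The cofinality of $i(\zeta)$ is uncountable in $H$. As $H$ is countably closed, it is really uncountable. The map $i$ is continuous at the successor cardinal $\zeta$, so $\cof(\zeta)>\omega$.
\end{itemize}

Let $\vec C\in M$ be a $\square_\eta$-sequence, and let $\vec D=k(\vec C)$. For club many limit ordinals $\xi<\zeta$, the ordinal $\xi^*=\sup k[\xi]$ is a limit point of $D_{\zeta^*}$. Fix such a $\xi$. Since $\otp(C_\xi)\le\eta=\crit(k)$, the set $k[C_\xi]$ is an initial segment of $D_{k(\xi)}$, and it is cofinal in $\xi^*$. Coherence gives
\[
D_{\zeta^*}\cap\xi^*=D_{\xi^*}=k[C_\xi].
\]
Therefore $D_{\zeta^*}\subseteq k[\zeta]$ and $\otp(D_{\zeta^*})\le\eta$.

Choose $\langle e_\xi:0<\xi<\zeta\rangle\in M$ such that $e_\xi$ maps $\eta$ onto $\xi$, and let $\vec{e}^{\,*}=k(\vec e\,)$. Then $e^*_{k(\xi)}[\eta]=k[\xi]$, so
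\[
k[\zeta]=\bigcup\{e^*_\delta[\eta]:0<\delta\in D_{\zeta^*}\}.
\]
The right side belongs to $K$ and has cardinality at most $\eta$ there. But its order type is $\zeta=\eta^{+K}$, a contradiction.
\end{proof}

Since $\gamma$ is regular in $K$, Lemma~\ref{small} lets us regard $\T$ as a tree on $M$. Its last model then has height at least $\tau$.

Choose an initial segment $P$ of $\bar K$ with $\bar\sigma<o(P)<\tau$ that has $Q(\bar\sigma)$ as a proper initial segment. Here the levels $Q(\delta)$ are computed in $\bar K$. If $\alpha\le\beta$ is a limit ordinal, then $\delta=\delta(\T\restr\alpha)\le\bar\sigma$ is a cardinal of $\bar K$ and $\ell_\alpha\ge\delta^{+\bar K}$. Hence:
\begin{itemize}
\item[$(*)$] $\lh(\T)<o(P)$, and for every limit $\alpha<\lh(\T)$ the level $Q(\delta(\T\restr\alpha))$ is a proper initial segment of both $P$ and $\M_\alpha$.
\end{itemize}
The next lemma completes the proof of Theorem~\ref{step}.

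\begin{lemma}\label{bound}
The last model of $\T$ has height less than $\tau$.
\end{lemma}

\begin{proof}
All structures in this proof have constants for the elements of $x$, so all embeddings fix $x$ pointwise. Let $T\in H$ be given by Lemma~\ref{template} for $M$ and $\mu$. Let $\mathfrak N$ be $(V_\chi,\in)$, expanded by a well-order and by constants for $M$, $P$ and $\T$.

Define a tree $U$, ordered by extension. A node consists of:
\begin{enumerate}
\item a chain $\mathfrak N_0\to\dots\to\mathfrak N_k$ of structures elementarily equivalent to $\mathfrak N$;
\item for each $i\le k$, an ordinal $\xi_i$ in the last model of $\T^{\mathfrak N_i}$, such that $\xi_{i+1}$ is less than the image of $\xi_i$;
\item commuting elementary embeddings $P^{\mathfrak N_i}\to P$;
\item a node of $T$ over the chain $M^{\mathfrak N_0}\to\dots\to M^{\mathfrak N_k}$.
\end{enumerate}
We also include an empty root. The set $H_{\mu^+}$, the theory of $\mathfrak N$ and all $\mu$-sequences from $P$ belong to $H$, and so do $T$ and $P$. Thus $U\in H$. In $H$ we have $|P|=\bar\sigma=\bar\sigma^\mu$ and $|T|\le\theta^+<\bar\sigma$, so $U$ has cardinality at most $\bar\sigma$ there.

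We claim that $U$ is well-founded. Suppose that it has an infinite branch, and let $\mathfrak N'$ be the direct limit of the chain in (1). Write $M'$, $P'$ and $\T'$ for its interpretations of the three constants.

By (4) and Lemma~\ref{template}(b), $M'$ embeds elementarily into $M$. By (3), $P'$ embeds elementarily into $P$, so it is an $F$-premouse. In particular $M'$ and $P'$ are well-founded, and $\mathfrak N'$ is an $\omega$-model. The statement $(*)$ holds in $\mathfrak N'$, so $\T'$ is indexed by ordinals of $P'$. It is therefore a genuine putative tree on $M'$: the ultrapowers and direct limits computed in $\mathfrak N'$ are isomorphic to the true ones.

By $(*)$ again, $\T'$ is guided, as witnessed by initial segments of $P'$. Lemma~\ref{guided} shows that its last model is well-founded. But the images of the $\xi_i$ form an infinite decreasing sequence of ordinals of that model. This proves the claim.

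The rank function of $U$ is computed in $H$, so the root has rank less than $\bar\sigma^{+H}=\tau$.

Now let $\zeta_0>\dots>\zeta_k$ be ordinals of the last model of $\T$. Collapse the Skolem hulls of $\{\zeta_0,\dots,\zeta_i\}$ in $\mathfrak N$, for $i\le k$. The collapses and the images of the $\zeta_i$ give (1) and (2). The inverse collapsing maps give (3). They also give a realization in $M$, and Lemma~\ref{template}(a) then gives (4). Longer decreasing sequences give longer nodes in this way. So the height of the last model is at most the rank of the root of $U$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{first} and~\ref{second}]
By Lemma~\ref{jonsson} it suffices to prove Theorem~\ref{second}. Let $\kappa=\aleph_\omega$. Choose $\mu=\aleph_n>2^{\aleph_0}$ so large that $(\mu,\lambda)$ is a Chang pair for arbitrarily large $\lambda<\kappa$. Lemma~\ref{lower} gives clause (i) of Fact~\ref{cmi}, and Theorem~\ref{step} gives clause (ii) in $V$.

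Let $g\subseteq\operatorname{Col}(\omega,\mu)$ be generic. In $V[g]$, $\kappa$ is still $\aleph_\omega$ and GCH holds on a final segment below it. If $\theta>\mu$ and $X$ is a Chang hull for $(\theta,\lambda)$ containing a name for a structure on $\lambda$, then $X[g]$ has the same ordinals as $X$. So $X\cap\lambda$ witnesses the Chang conjecture for that structure. The hypothesis of Theorem~\ref{second} therefore persists to $V[g]$, and Theorem~\ref{step} gives clause (ii) there too. Fact~\ref{cmi} finishes the proof.
\end{proof}

\section{Open Questions}

Cardinal arithmetic is used essentially in Lemma~\ref{closure}. Without it, closing a hull under short sequences may destroy the Chang property.

\begin{question}
Does Theorem~\ref{first} hold in ZFC alone, or when $\aleph_\omega$ is only assumed to be a strong limit?
\end{question}

\begin{question}
Under the hypothesis of Theorem~\ref{first}, is there an inner model of $\mathsf{AD}_\R$ in which $\Theta$ is regular?
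\end{question}

Lemma~\ref{template} needs $2^{\aleph_0}<\theta$, so it says nothing when $\theta=\aleph_1$.

\begin{question}
Does GCH together with $(\aleph_3,\aleph_2)\chang(\aleph_2,\aleph_1)$ imply that there is an inner model with a Woodin cardinal?
\end{question}

\section{Historical note}

The plan of comparing $K$ with its collapse in a J\'onsson hull, and of exploiting the Chang conjectures inside that hull, comes from \cite{Mit99,Ado19}. Schindler \cite{Schi} used closure under uncountable sequences to recover extenders in a Chang hull. Mitchell's work on the Chang model \cite{Mit17} indicates that countable closure is not enough for this purpose.

The cofinality claim in Lemma~\ref{closure} is a case of a lemma of Shelah. The labels in Lemma~\ref{template} are modelled on the trees of Shoenfield and of Martin and Solovay, and Lemma~\ref{bound} is a Kunen--Martin argument. Playing boundedness against weak covering recalls Steel's proof of $\Sigma^1_3$-correctness in \cite{Ste96}. The last part of Lemma~\ref{small} is the argument of Burke and Jensen that square fails at a subcompact cardinal.

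\end{document}
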